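\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\EE}{\mathbb E}
\newcommand{\JJ}{\mathbb J}
\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\UU}{\mathbb U}
\newcommand{\WW}{\mathbb W}
\newcommand{\NN}{\mathsf N}
\newcommand{\hh}{\mathfrak h}

\begin{document}

\title[Shannon mutual information in the critical Ising chain]{Finite size scaling of the Shannon mutual information in the critical Ising chain: M\"obius invariance and the chord law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Measuring every spin in the ground state of the periodic critical transverse field Ising chain produces a random configuration of $L$ signs. Since 2012 it has been observed numerically that the Shannon mutual information between an arc of $\ell$ signs and its complement has the form $\gamma\log(\frac L\pi\sin\frac{\pi\ell}L)+\kappa$. We prove this law, with a power saving error that is uniform in $L$, and with the same $\gamma$ in the longitudinal and transverse bases. It follows from the existence and M\"obius invariance of the scaling limit of the conditional mutual information. The main tool is a coupling between chains of different sizes, obtained from the positivity of a Fredholm Pfaffian. We show that $1/12\le\gamma\le1/6$, but do not determine the value of $\gamma$.
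\end{abstract}

\maketitle

\section{Introduction}
One of the best known signatures of conformal invariance in a quantum chain is the way in which entropies depend on the size of the system. In a critical periodic chain of $L$ sites, the entanglement entropy of an arc of $\ell$ sites grows as a multiple of the logarithm of the chord length
\[
d_L(\ell)=\frac L\pi\sin\frac{\pi\ell}L,
\]
the multiple being one third of the central charge \cite{CC04}. One may ask how much of this structure is left in the classical data obtained by measuring the spins.

The basic example is the critical Ising chain
\begin{equation}\label{H}
H=-\sum_{j=1}^L(Z_jZ_{j+1}+X_j),\qquad Z_{L+1}=Z_1,
\end{equation}
where $X_j,Y_j,Z_j$ are Pauli matrices. In the basis $\sigma\in\{\pm1\}^L$ which diagonalises the $Z_j$, its normalised ground state $\psi$ is positive, and the outcome of the measurement has law $p(\sigma)=\psi(\sigma)^2$. With $S_L(\ell)$ the Shannon entropy of $\ell$ consecutive spins under $p$, the mutual information of an arc and its complement is
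\[
I(\ell,L)=S_L(\ell)+S_L(L-\ell)-S_L(L).
\]
Um, Park and Hinrichsen \cite{UPH12} found numerically that
\begin{equation}\label{law}
I(\ell,L)\approx\gamma\log d_L(\ell)+\kappa,
\end{equation}
and Lau and Grassberger \cite{LG13} found the same form for a row of the classical Ising model. Alcaraz and Rajabpour \cite{AR13} conjectured \eqref{law} for critical chains in general, with $4\gamma$ equal to the central charge, and asked for a proof. St\'ephan \cite{St14} gave a field theoretic derivation for the free boson, which depends on the action being Gaussian. For \eqref{H} he confirmed the form \eqref{law} to high precision, but obtained $4\gamma=0.4801629(2)$ rather than $1/2$, and left open a derivation from first principles.

The Ising case is difficult because the usual replica method meets a phase transition exactly at the Shannon point; see \cite{St14} and the recent studies \cite{KMV26,Ra26}. Sahu, Zou and Hsieh \cite{SZH26} relate scaling forms of this type to conformal invariance of the conditional mutual information, and test them numerically. As far as we know, neither that invariance, nor \eqref{law}, nor even the convergence of $I(L/2,L)/\log L$ has been proved. Our aim is to prove all three. Throughout, $c$ and $C$ denote positive absolute constants which may change from line to line.

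\begin{theorem}\label{T1}
There are constants $\gamma\in[\frac1{12},\frac16]$ and $\kappa$ such that for all $1\le\ell\le L/2$
\[
I(\ell,L)=\gamma\log\Big(\frac L\pi\sin\frac{\pi\ell}L\Big)+\kappa+O(\ell^{-c}).
\]
The same holds, with the same $\gamma$ and another $\kappa$, if the $X_j$ are measured instead of the $Z_j$.
\end{theorem}

For disjoint sets of sites, write $I(U;W\mid V)$ for the mutual information of $\sigma_U$ and $\sigma_W$ given $\sigma_V$.

\begin{theorem}\label{T2}
Let $U,V,W$ be consecutive arcs with $u,v,w$ sites. Suppose that $u,v,w$ and $L-u-v-w$ are all at least $\delta L$. Then
\begin{equation}\label{cmi}
I(U;W\mid V)=\frac\gamma2\log\frac{d_L(u+v)\,d_L(v+w)}{d_L(v)\,d_L(u+v+w)}+O(\delta^{-C}L^{-c}).
\end{equation}
\end{theorem}

Convergence of correlation functions does not by itself give these statements, since an entropy depends on all functions of the spins, however fine. We construct instead a coupling between the outcomes in two chains whose circles are identified by a M\"obius map. Its density is, up to a negligible error, an overlap of two free fermion states, and the essential fact is that this overlap is positive.

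\subsection{Outline of the paper}
Section~\ref{S2} contains mixing estimates for the planar Ising model which remain valid after part of a row has been observed. In Section~\ref{S3} we show that conditional expectations given the spins of an arc vary slowly under single spin flips. The coupling is constructed in Section~\ref{S4}, where we also show that it carries slowly varying functions on an arc to functions on the image arc. In Section~\ref{S5} this is converted into M\"obius invariance of mutual informations, giving Theorem~\ref{T2}. Theorem~\ref{T1} is deduced in Section~\ref{S6}.

\subsection{A note on the value of the coefficient}
Our results concern the functional form \eqref{law}. They identify $\gamma$ as the constant in the scaling limit \eqref{cmi}, and they show that the finite size extrapolations in the literature have a limit to converge to. They do not evaluate $\gamma$. Both the conjectured value $1/8$ and the numerical value $0.12004\ldots$ lie in the interval of Theorem~\ref{T1}.

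\section{Mixing estimates in the presence of observed spins}\label{S2}

\subsection{Preliminaries}
Consider the square lattice drawn diagonally on a cylinder. Row $t\in\mathbb Z$ consists of the points $(j+t/2,\,t/2)$, with $j$ taken modulo $L$, and each site is joined to the two nearest sites in each adjacent row. Let $\mu$ be the critical Ising measure on this graph. The transfer matrix between rows commutes with \eqref{H} \cite{SM72}, so its left and right Perron vectors are $\psi$. Hence row $0$ has law $p$. Conditioning on infinite sets below is understood as a limit of long finite cylinders.

We use the FKG inequality, and the finite energy property that changing one spin changes a probability by a bounded factor. We also need two standard facts.
\begin{itemize}
\item[(R)] Let $C\le r\le L/100$. Given any spins outside $\{r/2<|z-x|<4r\}$, the annulus $\{r<|z-x|<2r\}$ contains a circuit of $+$ spins around $x$ with probability at least $c_0>0$, and likewise for $-$ spins. This follows from the crossing bounds of \cite{DHN11} and the Edwards--Sokal coupling.
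\item[(W)] In the plane, $\EE\sigma_x\sigma_y\asymp|x-y|^{-1/4}$ for $x\ne y$ \cite{MW73}.
\end{itemize}

For disjoint sets of sites $U,V,P$ put
\[
\varrho(U,V\mid P)=\frac{\mu(\sigma_U,\sigma_V\mid\sigma_P)}{\mu(\sigma_U\mid\sigma_P)\,\mu(\sigma_V\mid\sigma_P)},
\]
so that $I(U;V\mid P)=\EE\log\varrho(U,V\mid P)$. Let $\mathcal S$ be the event that every path from $U$ to $V$ contains a $+$ spin outside $U\cup V$.

\begin{lemma}\label{L1}
Fix $\sigma_P$ and let $\nu=\mu(\cdot\mid\sigma_P)$. If $\nu(\mathcal S\mid\sigma_{U\cup V}\equiv-)\ge q$, then $q^2\le\varrho(U,V\mid P)\le q^{-2}$ for all $\sigma_U,\sigma_V$. Moreover, the laws of $\sigma_U$ given any two values of $\sigma_V$ have ratio at most $q^{-2}$.
\end{lemma}

\begin{proof}
Write $\nu(\zeta\mid\xi)$ for the probability of $\sigma_U=\zeta$ given $\sigma_V=\xi$. Condition on $\sigma_V\equiv-$ and reveal the $-$ cluster of $V$. On $\mathcal S$ it is cut off from $U$ by $+$ spins, so the conditional law of $\sigma_U$ dominates $\nu(\cdot\mid+)$. Consequently
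\[
\nu(+\mid-)\ge q\,\nu(+\mid+),\qquad
q\,\nu(-\mid-)\le\nu(\mathcal S,\ \sigma_U\equiv-\mid\sigma_V\equiv-)\le\nu(-\mid+).
\]
The FKG lattice condition passes to marginals \cite{KR80}, so $\nu(\zeta\mid\xi)/\nu(\zeta\mid-)$ increases with $\zeta$. It therefore lies between $q$ and $1/q$, which gives both claims.
\end{proof}

\subsection{Screening}
From now on $P$ is a subset of row $0$. The bound (R) can fail after conditioning on $\sigma_P$, but for typical $\sigma_P$ it holds on many scales.

Fix $x$ in row $0$ and let $\mathcal A_k=\{2^{20k}<|z-x|<2^{20k+10}\}$. We consider only annuli with radii between $C$ and $L/100$. Each $\mathcal A_k$ contains three nested annuli as in (R), whose enlargements are disjoint. Let $q_k$ be the probability of a $+$ circuit in the middle one, given $\sigma_{P\cap\mathcal A_k}$ and given that all spins outside $\mathcal A_k$ are $-$.

Given any spins outside $\mathcal A_k$, the three annuli contain circuits of signs $-,+,-$ with probability at least $c_0^3$. On the other hand, condition on $\sigma_P$, on the innermost $-$ circuit of the first annulus and everything inside it, and on the outermost $-$ circuit of the third and everything outside it. By monotonicity the $+$ circuit then has probability at most $q_k$. Thus the conditional mean of $q_k$, given the spins outside $\mathcal A_k$, is at least $c_0^3$.

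Call $\mathcal A_k$ \emph{good} if $q_k\ge q:=c_0^3/2$. This depends only on $\sigma_{P\cap\mathcal A_k}$, and has probability at least $q$ given the spins outside $\mathcal A_k$. Hence
\begin{equation}\label{good}
\mu(\text{fewer than $qm/2$ of $m$ given annuli are good})\le e^{-cm}.
\end{equation}
If $P=\emptyset$, every annulus is good.

\begin{lemma}\label{L2}
Let $U$ lie in an arc of row $0$ of length $\ell$. Let the horizontal projection of $V$ be at distance at least $d\ge C$ from this arc. There is $\lambda=\lambda(\sigma_P)$ with $\lambda^{-1}\le\varrho(U,V\mid P)\le\lambda$ and
\[
\mu\big(\lambda>(t+t\ell/d)^C\big)\le Ct^{-c}\qquad(t\ge2).
\]
If $P=\emptyset$, then $\lambda\le(2+\ell/d)^C$.
\end{lemma}

\begin{proof}
Let $x_\pm$ be the points of row $0$ at distance $d/2$ beyond the two ends of the arc. Suppose first that $d/t\ge C$. By \eqref{good}, except with probability $Ct^{-c}$, each of $x_\pm$ is the centre of a good annulus with radii between $d/t$ and $d/4$.

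Draw the square with diagonal $x_-x_+$. Cover its sides, starting well inside the holes of the good annuli, by $O(\log(t+t\ell/d))$ overlapping annuli of type (R), arranged so that circuits in consecutive annuli must meet. Their radii are taken to be a small multiple of their distance from row $0$, so their enlargements avoid $U\cup V\cup P$. If all these annuli and the two good ones contain $+$ circuits, then $\mathcal S$ occurs. By FKG and (R), given $\sigma_P$ and $\sigma_{U\cup V}\equiv-$, this has probability at least $(t+t\ell/d)^{-C}$. Now apply Lemma~\ref{L1}.

If $d/t<C$, replace the good annuli by the requirement that all spins off row $0$ within a bounded distance of $x_\pm$ be $+$. This blocks paths in the same way, and has probability at least $c$ by finite energy. For $P=\emptyset$, take $t$ to be a large constant.
\end{proof}

\begin{prop}\label{screen}
Let $r\ge1$ and $R\ge Cr$. Let $U$ lie within distance $r$ of a point $x$ of row $0$, and let $V$ lie at distance at least $R$ from $x$.
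\begin{itemize}
\item[(a)] We have $\varrho(U,V\mid\emptyset)=1+O((r/R)^c)$.
\item[(b)] If $U,V,P$ are disjoint subsets of row $0$, then $I(U;V\mid P)\le C(r/R)^c$.
\item[(c)] For $Cr\le L\le L'$, the laws of $r$ consecutive spins in the chains of sizes $L$ and $L'$ have ratio $1+O((r/L)^c)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\sigma_P$ and $\zeta$. Regard the conditional probability of $\sigma_U=\zeta$ as a function of the spins outside $\mathcal A_k$, and let $k$ increase. By Lemma~\ref{L1}, after the first good annulus beyond radius $r$, its maximum is at most $q^{-2}$ times its minimum. Each further good annulus reduces its oscillation by a factor $1-q^2$, while its minimum never decreases. So $m\ge1$ good annuli between the radii $r$ and $R$ give $|\log\varrho|\le Ce^{-cm}$.

This proves (a). It also proves (c), since both laws are mixtures over boundary conditions on the same disc of radius $cL$. For (b), the event in \eqref{good} has probability $O((r/R)^c)$. Its contribution to $\EE\log\varrho$ is bounded by the Cauchy--Schwarz inequality, because $\EE(\log\lambda)^2\le C$ by Lemma~\ref{L2}.
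\end{proof}

\subsection{The relative sign of two arcs}
Write $[\sigma_A]$ for $\sigma_A$ modulo a global flip. For disjoint arcs put
\[
I^{\rm e}(A;B)=I([\sigma_A];[\sigma_B]).
\]
Functions which are invariant under the global flip will be called even.

\begin{lemma}\label{sign}
Let $A$ and $B$ have at least $R$ sites each, and let them be separated on one side by a gap of $r\ge1$ sites. Then $I(A;B)=I^{\rm e}(A;B)+\log2+O((r/R)^c)$.
\end{lemma}

\begin{proof}
The quantity $I^{\rm e}(A;B)+\log2-I(A;B)$ is the entropy of the relative sign of the two arcs, given $[\sigma_A]$ and $[\sigma_B]$. By Fano's inequality, it suffices to find a function $F$ which is odd in each of $\sigma_A$ and $\sigma_B$, and has $\mu(F\le0)\le C(r/R)^c$.

Let $M$ be a large constant. For $Cr\le M^k\le cR$, let $a_k$ be $M^{-7k/8}$ times the sum of the spins of $A$ at distance between $M^k$ and $2M^k$ from the gap. Define $b_k$ in the same way from $B$. By (W) and Proposition~\ref{screen}(c), $\EE a_kb_k\ge c$ and $\EE a_k^2,\EE b_k^2\le C$. Lebowitz' inequality \cite{Le74} gives $\EE a_k^4,\EE b_k^4\le C$. Hence the truncations $\bar a_k,\bar b_k$ at a large constant level still satisfy $\EE\bar a_k\bar b_k\ge c$.

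For $M$ large, Proposition~\ref{screen}(a) shows that this bound persists, with $c/2$, after conditioning on all larger scales. Azuma's inequality for $F=\sum_k\bar a_k\bar b_k$ completes the proof.
\end{proof}

\section{Free fermions and slowly varying functions}\label{S3}

\subsection{Preliminaries}
We recall the solution of the chain \cite{Pf70}. The Majorana operators
\[
\chi_{2j-1}=X_1\cdots X_{j-1}Z_j,\qquad\chi_{2j}=X_1\cdots X_{j-1}Y_j
\]
satisfy $X_j=i\chi_{2j-1}\chi_{2j}$ and $Z_jZ_{j+1}=i\chi_{2j}\chi_{2j+1}$. For $j=L$ the second identity holds on even vectors, with the convention $\chi_{m+2L}=-\chi_m$. Put $\theta_m=-m\pi/L$, and think of site $j$ as lying at the angle $\theta_{2j}$. With $r$ ranging over half-integers,
\begin{equation}\label{modes}
\chi_m=L^{-1/2}\sum_{0<r<L}\big(e^{-ir\theta_m}c_r+e^{ir\theta_m}c_r^*\big)
\end{equation}
defines canonical fermions $c_r$. They satisfy $c_r\psi=0$ and, under entrywise complex conjugation, $\overline{c_r}=-c_{L-r}$. On even vectors
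\begin{equation}\label{diag}
H=-\sum_{m=1}^{2L}i\chi_m\chi_{m+1}=E_0+4\sum_{0<r<L}\sin(\pi r/L)\,c_r^*c_r .
\end{equation}
Expectations in $\psi$ are invariant under $\chi_m\mapsto\chi_{m+1}$.

Let $\sigma^j$ be $\sigma$ with spin $j$ flipped. Put $R_j=\psi(\sigma^j)/\psi(\sigma)$, which lies between $c$ and $C$ by finite energy. For real $f$ define
\[
\nabla_jf=f(\sigma^j)-f(\sigma),\qquad\mathcal E(f)=L\sum_j\EE(\nabla_jf)^2.
\]
From $H\psi=E_0\psi$ we obtain
\begin{equation}\label{dir}
\langle f\psi,(H-E_0)f\psi\rangle=\tfrac12\sum_j\EE\,R_j(\nabla_jf)^2\le C\mathcal E(f)/L.
\end{equation}

\subsection{Locality of the flip ratios}
The next proof combines the usual localisation of a Hamiltonian by a smooth weight with the use of the square root of a marginal as a trial state, as in \cite{HH77}.

\begin{lemma}\label{local}
If $j$ is at distance $d\ge1$ from the complement of an arc $A$, then $\EE\Var(R_j\mid\sigma_A)\le Cd^{-2}$.
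\end{lemma}

\begin{proof}
We may assume that $d$ is large. Let $B=\{1,\dots,d\}$. Put $w_m=\sin(\pi m/(2d+1))$ for $1\le m\le2d$, and $w_m=0$ otherwise. The operator $H_B=-\sum_mw_mw_{m+1}\,i\chi_m\chi_{m+1}$ acts on the spins of $B$ only.

Write \eqref{diag} as $\sum h_{mm'}\chi_m\chi_{m'}$, with $h$ Hermitian and imaginary. The lowest eigenvalue of such a form is minus the trace norm of its matrix. The matrix of $H_B$ is $whw$, where $w=\operatorname{diag}(w_m)$. Furthermore $\|whw\|_1\le\tr(w^2|h|)$, and all diagonal entries of $|h|$ equal $e_0:=-E_0/2L=\langle\psi,i\chi_m\chi_{m+1}\psi\rangle$. Therefore
\[
H_B\ge-e_0\sum_mw_m^2\ge\langle\psi,H_B\psi\rangle-C/d .
\]

Test this on the vector $\sqrt{p(\sigma_B)}$. It gives $Z_jZ_{j+1}$ the same expectation as $\psi$ does. It gives $X_j$ the expectation $\EE\sqrt{\EE(R_j^2\mid\sigma_B)}$, in place of $\EE R_j$. The excess is at least $c\,\EE\Var(R_j\mid\sigma_B)$, so
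\[
\sum_{j\in B}w_{2j-1}w_{2j}\,\EE\Var(R_j\mid\sigma_B)\le C/d .
\]
Some site of $B$ thus has $\EE\Var(R_j\mid\sigma_B)\le Cd^{-2}$. Translate this site to the given one. The translate of $B$ lies in $A$, and further conditioning only decreases the mean variance.
\end{proof}

Now let $A,B$ be arcs separated on both sides by at least $\delta L$ sites. Let $v$ be a function of $\sigma_B$ with $\EE v^2=1$. Denote by $A_k$ the arc $A$ enlarged by $k$ sites at each end, where $0\le k\le m$ and $2\le m\le c\delta L$. Put $u_k=\EE(v\mid\sigma_{A_k})$.

By Lemma~\ref{L2}, the law of $\sigma_B$ given $\sigma_{A_k}$ has density at most $\lambda=\delta^{-C}$ with respect to its unconditioned law. So $\EE(v^2\mid\sigma_{A_k})\le\lambda$. By the inequalities of Cauchy--Schwarz and Pinsker, and Proposition~\ref{screen}(b) applied at each end of $A$,
\[
\EE(u_k-u_0)^2\le\lambda\sqrt{2I(A_k\setminus A;B\mid A)}\le\delta^{-C}(m/L)^c.
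\]
For $j\in A_k$ we have $u_k(\sigma^j)=\EE(vR_j^2\mid\sigma_{A_k})/\EE(R_j^2\mid\sigma_{A_k})$. Thus $\nabla_ju_k$ is a bounded multiple of the conditional covariance of $v$ and $R_j^2$, and Lemma~\ref{local} gives
\[
\|\nabla_ju_k\|_{L^2}\le C\sqrt\lambda\,/\operatorname{dist}(j,A_k^c).
\]
Average over $1\le k\le m$. For $j$ within $m$ of an end of $A$, the bound becomes $C\sqrt\lambda\,m^{-1}\log m$. For $j\in A$ at distance $d>m$ from the ends, it is $C\sqrt\lambda/d$. Summing the squares, we have proved the following.

\begin{prop}\label{smooth}
The function $\tilde u=m^{-1}\sum_{k=1}^mu_k$ depends only on $\sigma_{A_m}$, is even if $v$ is, and satisfies
\[
|\tilde u|\le\sqrt\lambda,\qquad\mathcal E(\tilde u)\le C\lambda\frac Lm\log^2m,\qquad\|\tilde u-\EE(v\mid\sigma_A)\|_{L^2}\le\delta^{-C}(m/L)^c.
\]
\end{prop}

\section{Coupling two chains}\label{S4}

\subsection{Preliminaries}
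In this section $L$ is large and $L/2\le L'\le2L$. Objects belonging to the chain of size $L'$ carry a prime. We fix a M\"obius map of the circle, written as an increasing function $g$ of the angle, whose derivative satisfies $1/2\le\dot g\le2$. We also set
\[
n=L^{1/2},\qquad\tau=L^{-1/10}.
\]

Let $\hh$ be the space of square integrable functions $\alpha(\theta)=\sum_{r>0}\alpha_re^{-ir\theta}$, with $r$ a half-integer. We regard it as a \emph{real} Hilbert space, with $(\alpha,\beta)=2\operatorname{Re}\sum\bar\alpha_r\beta_r$. Let $\NN$ multiply $\alpha_r$ by $r$, and let $\PP$ project onto the modes $r<n$.

The map $\UU f=\sqrt{\dot g}\,f\circ g$ is unitary on antiperiodic functions and commutes with complex conjugation. Since $g$ is a M\"obius map, $\UU$ restricts to an orthogonal map of $\hh$. It is bounded, as is its inverse, on the Sobolev space $H^{1/2}$, so $\UU\NN\UU^*\le C\NN$.

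Let $\mathcal F$ be the exterior Fock space over $\hh$, and let $\Gamma$ denote second quantisation. For $\alpha\in\PP\hh$ the matrices
\[
\alpha^\dagger=\sum_r(\alpha_rc_r^*-\bar\alpha_rc_{L-r}^*)
\]
are real and obey the canonical relations. Hence $\alpha^{(1)}\wedge\dots\wedge\alpha^{(2k)}\mapsto\alpha^{(1)\dagger}\cdots\alpha^{(2k)\dagger}\psi$ is an isometry from the even part of $\Gamma(\PP)\mathcal F$ into the even vectors of the chain. Extend it by zero to $\mathcal F$, and call its adjoint $\JJ$. The contraction
\begin{equation}\label{T}
\TT=\JJ^*\,\Gamma(e^{-\tau\NN}\,\UU\,e^{-\tau\NN})\,\JJ'
\end{equation}
satisfies $\TT\psi'=\psi$ and $\TT^*\psi=\psi'$. So $\psi(\sigma)\TT(\sigma,\sigma')\psi'(\sigma')$ is a signed measure with marginals $p$ and $p'$. We will show that it is essentially positive.

For an antisymmetric Hilbert--Schmidt operator $\KK$ on $\hh$, define the even vector $e^\KK\in\mathcal F$ by $\langle e^\KK,\alpha^{(1)}\wedge\dots\wedge\alpha^{(2k)}\rangle=\Pf[(\alpha^{(i)},\KK\alpha^{(j)})]$. The overlap of two such vectors is a Fredholm Pfaffian:
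\begin{equation}\label{fred}
\langle e^\KK,e^{\KK'}\rangle^2=\det(1-\KK\KK').
\end{equation}
The symmetrised basis vector of $\sigma$ is a fermionic Gaussian state, being a joint eigenvector of the $i\chi_{2j}\chi_{2j+1}$. Wick's theorem between two Gaussian states \cite{BB69} therefore gives
\begin{equation}\label{wick}
(\JJ^*\xi)(\sigma)=\psi(\sigma)\langle e^{\KK^0_\sigma},\xi\rangle,\qquad
(\beta,\KK^0_\sigma\alpha)=\frac{(\beta^\dagger\alpha^\dagger\psi)(\sigma)}{\psi(\sigma)},
\end{equation}
where $\KK_\sigma^0$ acts on $\PP\hh$.

Up to a phase, $\chi_m\chi_{m'}$ flips an arc of spins. By finite energy, Lemma~\ref{L2} with $P=\emptyset$, and flip symmetry, this changes $p$ by a factor at most $L^C$. Hence
\begin{equation}\label{poly}
|(c_r^*c_s^*\psi)(\sigma)|\le L^C\psi(\sigma).
\end{equation}

\subsection{A boundary value problem}
The ground state amplitudes of \eqref{H} are known to coincide with conformal blocks of equally spaced spin fields \cite{MRS17}. We need a related description of $\KK_\sigma^0$, which we derive directly.

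Let $f$ be holomorphic in a strip $0<\operatorname{Im}\theta<t$, with $f(\theta+2\pi)=-f(\theta)$. We say that $f$ \emph{has boundary condition} $\sigma$ if
\[
\phi(\theta)=-ie^{-iL\theta/2}\sqrt{1-e^{2iL\theta}}\,f(\theta)
\]
continues analytically across the real line, is real there, and satisfies
\begin{equation}\label{node}
\phi(\theta_{2j+1})=-\sigma_j\sigma_{j+1}\,\phi(\theta_{2j})\qquad\text{for all }j.
\end{equation}
As in Smirnov's treatment of the Ising fermion \cite{Sm10}, and its extension to free boundary arcs \cite{Iz15}, the useful object is the harmonic function
\[
h=\operatorname{Re}\int f^2\,d\theta,\qquad f^2=\frac{\phi^2}{2i\sin L\theta}.
\]
Call $(\theta_{2j},\theta_{2j-1})$ a site interval, and $(\theta_{2j+1},\theta_{2j})$ a bond interval. On each interval $h$ is constant, and its inward normal derivative is
\begin{equation}\label{normal}
\frac{\phi^2}{2\sin L\theta}.
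\end{equation}
This is nonnegative on site intervals and nonpositive on bond intervals.

Near $\theta_m$ the function $h$ is bounded, and on passing $\theta_m$ from right to left it jumps by $(-1)^m\pi\phi(\theta_m)^2/2L$. By \eqref{node}, $h$ takes a single value $h_0$ on all site intervals. On the $j$th bond interval it takes the value $h_0+\pi\phi(\theta_{2j})^2/2L$. In particular $h$ is periodic.

\begin{lemma}\label{K}
There is a real-linear antisymmetric matrix $\KK_\sigma$ on $\hh$, with entries at most $L^C$ and with $\PP\KK_\sigma\PP=\KK^0_\sigma$, which has the following property. Whenever $|\alpha_r|=O(e^{-tr})$ with $t>0$, the function
\begin{equation}\label{f}
f(\theta)=\sum_{r>0}\alpha_re^{-ir\theta}+\sum_{r>0}\overline{(\KK_\sigma\alpha)_r}\,e^{ir\theta},\qquad0<\operatorname{Im}\theta<t,
\end{equation}
has boundary condition $\sigma$.
\end{lemma}

\begin{proof}
Let $\alpha$ have finitely many modes, and let $\beta$ be the negative frequency part of $\sqrt{1-e^{2iL\theta}}\,\alpha(\theta)$. Put
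\[
\Phi_0(\theta)=\sum_{r>0}\big(\beta_re^{-ir\theta}-\bar\beta_re^{i(L+r)\theta}\big).
\]
Reducing frequencies modulo $2L$, we see that $\Phi_0$ agrees at all the $\theta_m$ with a sum $\sum_{0<r<L}(\xi_re^{-ir\theta}+y_re^{ir\theta})$. Define
\[
\Xi=\sum_r\xi_rc_r^*\psi,\qquad x_r=\frac{(c_r^*\Xi)(\sigma)}{\psi(\sigma)},\qquad\Phi=\Phi_0+\sum_{0<r<L}(x_r-y_r)e^{ir\theta}.
\]
By \eqref{modes}, $\Phi(\theta_m)=\sqrt L\,(\chi_m\Xi)(\sigma)/\psi(\sigma)$. From $i\chi_{2j}\chi_{2j+1}=Z_jZ_{j+1}$ we get $\Phi(\theta_{2j+1})=i\sigma_j\sigma_{j+1}\Phi(\theta_{2j})$. This is \eqref{node} for $\phi=-ie^{-iL\theta/2}\Phi$.

Replace $\phi$ by its real part on the real line. This preserves \eqref{node}, and alters only the frequencies of $\Phi$ between $0$ and $L$. Then $f=\Phi/\sqrt{1-e^{2iL\theta}}$ has boundary condition $\sigma$ and negative frequency part $\alpha$. We define $\KK_\sigma\alpha$ by \eqref{f}.

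The period of $h$ is $2\pi(\alpha,\KK_\sigma\alpha)$. It vanishes, so $\KK_\sigma$ is antisymmetric. The Taylor coefficients of $(1-z)^{1/2}$ are summable and those of $(1-z)^{-1/2}$ are bounded, so \eqref{poly} bounds the entries. The same bounds allow passage to exponentially decaying $\alpha$.

Finally let $\alpha\in\PP\hh$. Then $\beta=\alpha$, $y=0$ and $\Xi=\alpha^\dagger\psi$. Also $\bar x_r=-x_{L-r}$, so $\phi$ is already real. The coefficient of $e^{ir\theta}$ in $f$ is $x_r$ for $0<r<n$. Comparison with \eqref{wick} gives $\PP\KK_\sigma\PP=\KK_\sigma^0$.
\end{proof}

\subsection{Positivity}
For $t>0$ put $\KK_t=e^{-t\NN}\KK_\sigma e^{-t\NN}$ and $\KK'_t=e^{-t\NN}\KK'_{\sigma'}e^{-t\NN}$. These operators are of trace class.

\begin{prop}\label{pos}
For all $\sigma,\sigma'$ and $t>0$ we have $\langle e^{\KK_t},\Gamma(\UU)e^{\KK'_t}\rangle>0$.
\end{prop}

\begin{proof}
The overlap is real, is continuous in $t$, and tends to $1$ as $t\to\infty$. So it suffices to show that it never vanishes. If it does, then by \eqref{fred} there is a nonzero $v\in\hh$ with $v=\UU\KK'_t\UU^*\KK_tv$. Put $v'=\UU^*\KK_tv$.

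Let $f$ be given by \eqref{f} with $\alpha=e^{-t\NN}v$. Let $f'$ be the corresponding function for the second chain, formed from $e^{-t\NN}v'$. On the upper edges of the two strips,
\[
f(\cdot+it)=v+\overline{\KK_tv},\qquad\UU\big[f'(\cdot+it)\big]=\KK_tv+\bar v.
\]
These functions are real analytic, and each is the complex conjugate of the other.

Reduce both strips modulo $2\pi$, reflect the second, and sew their upper edges together by $g$. The result is a conformal annulus. The identity above says that the forms $f^2d\theta$ and $\overline{f'^2d\theta}$ agree along the seam, so they continue each other analytically. After adding a constant to $h'$, the functions $h$ and $h'$ therefore form one bounded harmonic function on the annulus. It is not constant, since $v\ne0$.

Its boundary values are at least $h_0$ on one boundary circle and at least $h'_0$ on the other. By symmetry assume $h_0\le h_0'$. Then $h_0$ is the global minimum. By Hopf's lemma, the inward normal derivative is strictly positive on every interval of the first circle on which $h=h_0$.

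By \eqref{normal}, $\phi$ has no zero inside a site interval. It has none at an endpoint either. Indeed, $h$ would then equal $h_0$ on the adjacent bond interval, where \eqref{normal} is nonpositive.

So $\phi$ keeps its sign along each closed site interval, and by \eqref{node} one turn around the circle multiplies this sign by $\prod_j(-\sigma_j\sigma_{j+1})=(-1)^L$. But $f$ is antiperiodic, which means that $\phi(\theta-2\pi)=-(-1)^L\phi(\theta)$. This is a contradiction.
\end{proof}

It remains to remove the modes $r\ge n$. By \eqref{fred} and Hadamard's inequality,
\[
\|e^{\KK_{\tau/2}}\|^4\le\prod_{r>0}(1+L^Ce^{-\tau r})^2\le\exp(C\tau^{-1}\log^2L).
\]
Since $e^{\KK_\tau}=\Gamma(e^{-\tau\NN/2})e^{\KK_{\tau/2}}$, it follows that
\[
\|e^{\KK_\tau}-\Gamma(\PP)e^{\KK_\tau}\|\le\exp(-\tau n/2+C\tau^{-1}\log^2L).
\]
Here $\tau n=L^{2/5}$ and $\tau^{-1}=L^{1/10}$, and the same bounds hold for the second chain. By \eqref{T} and \eqref{wick}, $\TT(\sigma,\sigma')/\psi(\sigma)\psi'(\sigma')$ thus differs by less than $1/L$ from the overlap in Proposition~\ref{pos} at $t=\tau$. This gives the coupling.

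\begin{prop}\label{coupling}
For large $L$,
\[
\Pi(\sigma,\sigma')=\frac{L\,\psi(\sigma)\TT(\sigma,\sigma')\psi'(\sigma')+p(\sigma)p'(\sigma')}{L+1}
\]
is a probability measure with marginals $p$ and $p'$.
\end{prop}

\subsection{Transfer of local functions}
The last step below uses the positivity of $\psi'$ to turn a commutation relation into conditional independence. This is close in spirit to the arguments of Hastings \cite{Ha16} for non-negative wavefunctions.

\begin{prop}\label{transfer}
Let $f$ be an even function of the spins of an arc $A$, with $|f|\le1$ and $\mathcal E(f)\le L^{1/20}$. Let $L^{-1/30}\le\eta\le1/2$, and let $A'$ consist of the sites of the second chain within angle $2\eta$ of $g(A)$. Then
\[
\|f-\EE_\Pi(f\mid\sigma'_{A'})\|_{L^2(\Pi)}\le C\eta^{-C}L^{-c}.
\]
\end{prop}

\begin{proof}
Write $\approx$ for equality up to $O(L^{-c})$, in norm in the case of vectors.

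\emph{Step 1: $f$ is nearly determined by $\sigma'$.} Call the expectation of the second quantised $\NN$ the energy. By \eqref{diag} and \eqref{dir}, the vector $\JJ f\psi$ has energy at most $C\mathcal E(f)$, and $\|f\psi-\JJ^*\JJ f\psi\|^2\le C\mathcal E(f)/n$. The map $\Gamma(\UU^*)$ increases the energy by at most a constant factor. A vector of energy $E$ is moved by at most $\sqrt{\tau E}$ by $\Gamma(e^{-\tau\NN})$, and by at most $\sqrt{E/n}$ by $\Gamma(\PP)$.

Put $\WW=\JJ'^*\Gamma(\UU^*)\JJ$ and $F=\EE_\Pi(f\mid\sigma')$. The above gives
\[
F\psi'\approx\TT^*f\psi\approx\WW f\psi,\qquad\|\WW f\psi\|\approx\|f\psi\|.
\]
Hence $\EE_\Pi(f-F)^2=\|f\psi\|^2-\|F\psi'\|^2\approx0$. The same argument applies to $f^2$, since $\mathcal E(f^2)\le4\mathcal E(f)$. As $\EE_\Pi(f^2\mid\sigma')\approx F^2$ in $L^2$, we also have $F^2\psi'\approx\WW f^2\psi$.

\emph{Step 2: an approximate commutation relation.} Divide the second chain into three parts: the set $V$ of sites within angle $\eta$ of $g(A)$, the buffer $P=A'\setminus V$, and the complement $U$ of $A'$. If $U$ is empty, Step 1 finishes the proof. Otherwise let $\MM$ be any contraction which acts on the arc $U\cup P$ and commutes with the global flip. We claim that
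\begin{equation}\label{comm}
\langle F^2\psi',\MM\psi'\rangle\approx\langle F\psi',\MM F\psi'\rangle.
\end{equation}

To see this we realise both chains in one Fock space. Complexify $\mathcal F$, and write the creation operator of $\alpha\in\hh$ as $\sum_r(\alpha_ra_r^*+\bar\alpha_rb_r^*)$. Adjoin independent fermions $d_r$ and $d_r'$, and let $\Omega$ be the joint vacuum. Let $0\le\omega\le1$ be a smooth even function, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. With $\omega_r=\omega(r/n)$, represent the first chain by
\[
c_r\mapsto\omega_ra_r+\sqrt{1-\omega_r^2}\,d_r,\qquad
c_{L-r}\mapsto-\omega_rb_r+\sqrt{1-\omega_r^2}\,d_{L-r}\qquad(0<r\le L/2).
\]
Represent the second chain in the same way, using $d'_r$ and the conjugates of $a_r,b_r$ by $\Gamma(\UU)$. Denote represented operators by a hat.

There are isometries $\iota,\iota'$ from the two chains which intertwine these representations and send $\psi,\psi'$ to $\Omega$. They satisfy $\iota\JJ^*\JJ=\JJ$ and $\iota'\WW=\Gamma(\UU\PP\UU^*)\JJ$. The energy bounds of Step 1 therefore give $\iota'F^k\psi'\approx\hat f^k\Omega$ for $k=1,2$. So the difference of the two sides of \eqref{comm} is $\approx\langle\hat f\Omega,[\hat f,\hat\MM]\Omega\rangle$.

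On even vectors, $f$ and $\MM$ are even polynomials, of norm at most $1$, in the Majorana operators of their respective arcs. Apart from terms in the $d_r$, the operator $\hat\chi_m$ consists of the fields of $a$ and $b$ smeared with $L^{-1/2}k(\cdot-\theta_m)$, where
\[
k(\theta)=\sum_{r\in\mathbb Z+1/2}\omega_re^{ir\theta},\qquad|k(\theta)|\le C_N\,n(1+n|\theta|)^{-N}\quad(|\theta|\le\pi)
\]
for every $N$. For $\hat\chi'_{m'}$ the smearing function is $L'^{-1/2}\,\UU k(\cdot-\theta'_{m'})$, which is concentrated at $g^{-1}(\theta'_{m'})$. Since $n\eta\ge L^{2/5}$, we get $|\{\hat\chi_m,\hat\chi'_{m'}\}|\le L^{-20}$ whenever $m$ belongs to $A$ and $m'$ to $U\cup P$.

We thus have two orthonormal families of $O(L)$ Majorana operators, with mutual inner products at most $L^{-20}$. By Gram--Schmidt, the second family is made orthogonal to the first by a rotation whose generator has trace norm $O(L^{-10})$. This rotation is implemented by a unitary within $O(L^{-10})$ of the identity. Even polynomials in orthogonal families commute. Hence $\|[\hat f,\hat\MM]\|=O(L^{-10})$, which proves \eqref{comm}.

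\emph{Step 3: resampling.} Take for $\MM$ the orthogonal projection with kernel
\[
\MM(s,\tilde s)=\mathbf 1(s_{A'}=\tilde s_{A'})\sqrt{p'(s_U\mid s_P)\,p'(\tilde s_U\mid s_P)}.
\]
The difference of the two sides of \eqref{comm} is then
\[
\frac12\sum_{s,\tilde s}\psi'(s)\MM(s,\tilde s)\psi'(\tilde s)\big(F(s)-F(\tilde s)\big)^2\ \ge\ \EE\big[\lambda^{-1}\Var(F\mid\sigma'_{A'})\big].
\]
Here we used $p'(s_U\mid s_P)\ge\lambda^{-1}p'(s_U\mid s_{A'})$, with $\lambda=\lambda(s_P)$ from Lemma~\ref{L2} and $d\asymp\eta L$. For every $t\ge2$ it follows that
\[
\EE\Var(F\mid\sigma'_{A'})\le C(t/\eta)^CL^{-c}+Ct^{-c}.
\]
Choose $t$ to be a small power of $L$, and combine with Step 1.
\end{proof}

\section{M\"obius invariance of mutual informations}\label{S5}

In this section an arc of the circle is identified with the set of sites which it contains. A subscript indicates the size of the chain, and $g$ and $L'$ are as in Section~\ref{S4}.

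\subsection{Two separated arcs}

\begin{prop}\label{two}
If the arcs $A,B$ and the two gaps between them each occupy a fraction at least $\delta$ of the circle, then
\[
|I^{\rm e}_L(A;B)-I^{\rm e}_{L'}(gA;gB)|\le C\delta^{-C}L^{-c}.
\]
\end{prop}

\begin{proof}
Take $\eta=L^{-\epsilon}$, with $\epsilon>0$ a small absolute constant. We may assume that $L$ is large and $\eta\le c\delta$, since otherwise the bound is trivial for large $C$. Let $A',B'$ be the neighbourhoods of $gA,gB$ of angular width $4\eta$.

Let $\varrho$ be the density of the law of $([\sigma_A],[\sigma_B])$ with respect to the product of its marginals. By Lemma~\ref{L2}, $\lambda^{-1}\le\varrho\le\lambda$ with $\lambda=\delta^{-C}$. On the cylinder, $\sigma_A$ and $\sigma_B$ are independent given the spins on the two vertical lines through the midpoints of the gaps. The integral operator with kernel $\varrho$ therefore factors through the $L^2$ space of those spins. By Lemma~\ref{L2} again, both factors have kernels bounded by $\lambda$. So there is a singular value expansion in orthonormal even functions,
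\[
\varrho=\sum_js_j\,u_j(\sigma_A)\,v_j(\sigma_B),\qquad\sum_js_j\le\lambda^2.
\]

We have $s_ju_j=\EE(v_j\mid\sigma_A)$. Approximate this by the function $\tilde u$ of Proposition~\ref{smooth}, with $m=\lfloor\eta L/2\pi\rfloor$, and apply Proposition~\ref{transfer} to $\tilde u/\sqrt\lambda$. For $\epsilon$ small this gives even functions $u_j'$ of $\sigma'_{A'}$ with
\[
|s_ju_j'|\le\lambda,\qquad s_j\|u_j-u'_j\|_{L^2(\Pi)}\le\epsilon_1:=C\delta^{-C}L^{-c}.
\]
In the same way we obtain even functions $v'_j$ of $\sigma'_{B'}$.

For $0<s<1$, let $\varrho'$ be the sum $\sum_{s_j\ge s}s_ju'_jv'_j$, truncated to the range $[\lambda^{-1},\lambda]$. Since $\sum_{s_j<s}s_j^2\le s\lambda^2$,
\[
\EE|\varrho-\varrho'|\le\lambda^2\sqrt s+2\lambda^3\epsilon_1s^{-2}.
\]
This holds under $\Pi$. It also holds when the variables of $A,A'$ and those of $B,B'$ are drawn from two independent copies of $\Pi$; we write $\EE_\otimes$ for the latter expectation. Take $s$ to be a small negative power of $L$. The variational formula for relative entropy gives
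\[
I^{\rm e}_{L'}(A';B')\ge\EE_\Pi\log\varrho'-\log\EE_\otimes\varrho'\ge I_L^{\rm e}(A;B)-C\delta^{-C}L^{-c}.
\]

If an arc $A_1$ is extended to an arc $A_2$, then $I^{\rm e}(A_1;B)$ increases by at most $I(A_2\setminus A_1;B\mid A_1)$. By Proposition~\ref{screen}(b), shrinking $A',B'$ to $gA,gB$ therefore costs $O((\eta/\delta)^c)$. This proves one inequality. The other follows on exchanging the two chains.
\end{proof}

\subsection{Three consecutive arcs}
We now prove Theorem~\ref{T2}. Remove from the middle of $V$ an arc $G$ which occupies a fraction $\delta L^{-\epsilon}$ of the circle, with $\epsilon$ small. This leaves arcs $V_1$ and $V_2$, adjacent to $U$ and $W$ respectively.

Let $B$ be any of $V$, $UV$, $VW$, $UVW$. By Proposition~\ref{screen}(b), the entropy of $\sigma_G$ given $\sigma_{B\setminus G}$ is the same for all four choices, up to $O(L^{-c})$. Hence
\[
I(U;W\mid V)=I(UV_1;V_2W)-I(UV_1;V_2)-I(V_1;V_2W)+I(V_1;V_2)+O(L^{-c}).
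\]
By Lemma~\ref{sign}, each $I$ on the right may be replaced by $I^{\rm e}$. The same holds for the images of these arcs under $g$. Proposition~\ref{two} now gives
\begin{equation}\label{inv}
|I_L(U;W\mid V)-I_{L'}(gU;gW\mid gV)|\le C\delta^{-C}L^{-c}.
\end{equation}

Take $g$ to be the identity, and sum \eqref{inv} over successive doublings of $L$. We see that $I_L(U;W\mid V)$ has a limit $J$, which it approaches with error $O(\delta^{-C}L^{-c})$. By \eqref{inv}, $J$ is invariant under a neighbourhood of the identity in the M\"obius group, and so under the whole group. Thus $J$ is a function of the cross ratio
\[
x=\frac{|UV|\,|VW|}{|V|\,|UVW|}\in(1,\infty),
\]
where $|\cdot|$ denotes the chord of an arc.

Split $U$ into consecutive arcs $U_0,U_1$. The chain rule reads
\[
I(U_0U_1;W\mid V)=I(U_1;W\mid V)+I(U_0;W\mid U_1V).
\]
The two cross ratios on the right can be prescribed arbitrarily, and their product is the cross ratio on the left. So $J(xy)=J(x)+J(y)$. As $J\ge0$, it follows that $J(x)=\frac\gamma2\log x$ for some $\gamma\ge0$. This proves Theorem~\ref{T2}.

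\section{The chord law}\label{S6}

\subsection{Arcs of all sizes}
To reach $I(\ell,L)$ we need Theorem~\ref{T2} also when $V$, or the unobserved gap, is much shorter than $L$. Put $e(\ell)=S_L(\ell)-\frac\gamma2\log d_L(\ell)$. Then
\[
\Delta(u,v,w)=e(u+v)+e(v+w)-e(v)-e(u+v+w)
\]
is the error term in \eqref{cmi}.

\begin{lemma}\label{all}
Let $z=L-u-v-w$ and $\rho=\min(v,z)\ge1$. If $u\le\rho$, then $|\Delta(u,v,w)|\le C\rho^{-c}$.
\end{lemma}

\begin{proof}
We have $\Delta(u,v,w_1+w_2)=\Delta(u,v,w_1)+\Delta(u,v+w_1,w_2)$. Cut $W$ into pieces, each no longer than its own value of $\rho$, with boundedly many pieces for each dyadic range of that value. This reduces the claim to the case $w\le\rho$. We may also assume that $\rho$ is large. Fix a small $\epsilon>0$.

Suppose that $\min(u,w)\le\rho^{1-\epsilon}$. Then $I(U;W\mid V)=O(\rho^{-c})$ by Proposition~\ref{screen}(b). The logarithm in \eqref{cmi} obeys the same bound, because the cross ratio equals $1+d_L(u)d_L(w)/d_L(v)d_L(z)$.

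Suppose next that $\min(u,w)>\rho^{1-\epsilon}$. If $L\le L_1:=\lceil\rho^{1+2\epsilon}\rceil$, Theorem~\ref{T2} applies with $\delta\ge c\rho^{-3\epsilon}$ and gives the claim. If $L>L_1$, shorten the longer of $V$ and the gap until the chain has size $L_1$. This changes the logarithm by $O(\rho^{-c})$. It remains to show the same for $I(U;W\mid V)$.

If two laws have ratio $1+O(\epsilon')$, their conditional mutual informations differ by $O(\epsilon')(1+I)$, where $I$ is either of the two. This follows from $\EE|\log\varrho|\le I+2$. In the chain of size $L_1$ we have $I\le C$ by Theorem~\ref{T2}.

When $v=\rho$, the arc $UVW$ has at most $3\rho$ sites, and Proposition~\ref{screen}(c) applies directly. When $z=\rho$, first replace $V$ in both chains by its part $V_0$ within distance $\rho^{1+\epsilon}$ of the gap. The error is at most $I(U\cup W;V\setminus V_0\mid V_0)=O(\rho^{-c})$. Then apply Proposition~\ref{screen}(c).
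\end{proof}

\subsection{Complementary arcs}
Let
\[
G_L(\ell)=I(\ell,L)-\gamma\log d_L(\ell)=e(\ell)+e(L-\ell)-S_L(L).
\]
For $r<\ell\le\min(2r,L/2)$ we have $G_L(\ell)-G_L(r)=\Delta(\ell-r,\,r,\,L-\ell-r)$, and here $\rho=r$. Summing the bound of Lemma~\ref{all} over dyadic scales gives
\begin{equation}\label{G1}
|G_L(\ell)-G_L(r)|\le Cr^{-c}\qquad(r\le\ell\le L/2).
\end{equation}

By Proposition~\ref{screen}(b), $I(r,L)$ differs by $O((r/L)^c)$ from the mutual information between the arc and the other sites within distance $\sqrt{rL}$ of it. Proposition~\ref{screen}(c) then gives
\begin{equation}\label{G2}
|G_L(r)-G_{L'}(r)|\le Cr(r/L)^c\qquad(Cr\le L\le L').
\end{equation}
So $G_\infty(r)=\lim_{L\to\infty}G_L(r)$ exists, and by \eqref{G1} it equals $\kappa+O(r^{-c})$ for some constant $\kappa$. Use \eqref{G1} and \eqref{G2} with $r=\min(\ell,\lfloor L^\epsilon\rfloor)$ and $\epsilon$ small. We conclude that $G_L(\ell)=\kappa+O(\ell^{-c})$, which is the formula of Theorem~\ref{T1}.

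\subsection{The transverse basis}
By invariance under $\chi_m\mapsto\chi_{m+1}$, the outcomes of the $X_j$ have the same joint law as the products $\sigma_j\sigma_{j+1}$. Their mutual information is therefore
\[
S_L(\ell+1)+S_L(L-\ell+1)-S_L(L)-\log2 .
\]
By Lemma~\ref{all} with $u=1$, the increments $S_L(k+1)-S_L(k)$ for $r\le k\le L-r$ agree up to $O(r^{-c})$. By Proposition~\ref{screen}(c), the increment at $k=r$ is within $O((r/L)^c)$ of its limit as $L\to\infty$. With the same choice of $r$ as above, the increments at $k=\ell$ and $k=L-\ell$ thus both equal $s_\infty+O(\ell^{-c})$, for a constant $s_\infty$. The formula of Theorem~\ref{T1} follows, with $\kappa$ replaced by $\kappa+2s_\infty-\log2$.

\subsection{Bounds on the coefficient}
Let $\rho_A$ be the reduced density matrix of an arc $A$ of $\ell$ sites, and let $B$ be the complement of $A$. Holevo's bound gives $I(\ell,L)\le-\tr\rho_A\log\rho_A$. In the other direction, $\|\rho_A\|^{1/2}$ is the largest singular value of the matrix $\psi(\sigma_A,\sigma_B)$. So, by Jensen's inequality,
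\[
\|\rho_A\|^{1/2}\ge\sum_\sigma\psi(\sigma)\sqrt{p(\sigma_A)p(\sigma_B)}\ge e^{-I(\ell,L)/2}.
\]
In the infinite chain it is known that
\[
-\tr\rho_A\log\rho_A\sim\tfrac16\log\ell,\qquad-\log\|\rho_A\|\sim\tfrac1{12}\log\ell.
\]
These are the results of \cite{JK04} and \cite{EC05} for the XX chain, halved by the decomposition of that chain into two Ising chains \cite{IJ08}. Letting first $L\to\infty$ and then $\ell\to\infty$ gives $1/12\le\gamma\le1/6$. This completes the proof of Theorem~\ref{T1}.

\end{document}
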